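\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\EB}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\newcommand{\eqd}{\stackrel{d}{=}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title{\bf The Airy process characterizes\\ the directed landscape}
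\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The directed landscape is a random directed metric with independent increments, whose distances between a point and a line are parabolic Airy processes. We show that it is the only one. No spatial independence, stationarity, scale invariance or continuity is assumed. The earlier characterization of Dauvergne and Zhang requires the multi-time law of the KPZ fixed point, or its multipoint law for all initial data. From the one-point Fredholm determinant we extract a linear and a bilinear identity for the Brownian scattering data, and these turn the multipoint determinants into martingales. Examples include last passage percolation and directed polymers with arbitrary i.i.d.\ weights, for which convergence to the Airy process implies finite-dimensional convergence to the directed landscape.
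\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cA$ be the stationary Airy$_2$ process \cite{PS,J}. This paper shows that the parabolic processes
\begin{equation}\label{airy}
\cA_t(x):=t^{1/3}\cA(t^{-2/3}x)-\frac{x^2}{t},\qquad t>0,
\end{equation}
determine the directed landscape $\cL(x,s;y,t)$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV} among all random directed metrics with independent increments. The landscape is the conjectured scaling limit of all metric models in the KPZ class. It depends on four variables, while \eqref{airy} describes what is seen when three of them are frozen.

As a first example, put i.i.d.\ real weights on $\Z^2$. The weight of an up-right path is the sum of the weights of its vertices, the first one excluded. Let $G(p,q)$ be either the maximal weight of a path from $p$ to $q$, or the polymer free energy $\beta^{-1}\log\sum_{\rm paths}e^{\beta\cdot{\rm weight}}$, $\beta>0$. Under mild conditions on the weights, one expects that there are constants $c_1\in\R$ and $c_2,c_3>0$ such that
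\begin{equation}\label{lpp}
\left(\frac{G\big(0,(n+k_i,n-k_i)\big)-c_1n}{c_2n^{1/3}}\right)_{i\le m}
\Longrightarrow\big(\cA_1(x_i)\big)_{i\le m}
\quad\text{whenever}\quad\frac{k_i(n)}{c_3n^{2/3}}\to x_i ,
\end{equation}
for every $m$. A seemingly much stronger conjecture is that the whole field
\begin{equation}\label{field}
\cM^n(x,s;y,t):=\frac{G\big(p_n(x,s),p_n(y,t)\big)-c_1(\lfloor tn\rfloor-\lfloor sn\rfloor)}{c_2n^{1/3}}
\end{equation}
converges to $\cL$, where $p_n(x,s):=\lfloor sn\rfloor(1,1)+\lfloor c_3xn^{2/3}\rfloor(1,-1)$. For last passage percolation, Dauvergne and Vir\'ag \cite{DV} deduced this, together with the convergence of geodesics, from convergence to the entire Airy line ensemble. We shall see that, for finite-dimensional distributions, the top line \eqref{lpp} is enough.

A second example comes from the renormalization picture of Corwin, Quastel and Remenik \cite{CQR}. For a random continuous function $S$ on $\R^2$, set $S_t(x,y):=t^{1/3}S(t^{-2/3}x,t^{-2/3}y)$. The Airy sheet $\cL(\cdot,0;\cdot,1)$ solves the fixed point equation
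\begin{equation}\label{fixed}
\sup_z\big(S_s(\cdot,z)+S'_t(z,\cdot)\big)\eqd S_{s+t}\qquad\text{for all }s,t>0,
\end{equation}
where $S'$ is an independent copy of $S$. We shall see that no other solution has Airy marginals.

Some notation is needed for the precise statements. Let $\cM$ be a random real function on $\Q^4_\uparrow:=\{(x,s;y,t)\in\Q^4:s<t\}$, and write $\cM_{s,t}(x,y):=\cM(x,s;y,t)$. Consider the following conditions, each required for all rational values of the variables.
\begin{itemize}
\item[(I)] For $t_0<\dots<t_k$, the functions $\cM_{t_0,t_1},\dots,\cM_{t_{k-1},t_k}$ are independent.
\item[(T)] For $r<s<t$, almost surely $\cM_{r,t}(x,y)\ge \cM_{r,s}(x,z)+\cM_{s,t}(z,y)$.
\item[(C)] For $r<s<t$, almost surely $\cM_{r,t}(x,y)=\sup_{z\in\Q}\big(\cM_{r,s}(x,z)+\cM_{s,t}(z,y)\big)$.
\item[(A$_+$)] $\big(\cM_{s,t}(x,x+z)\big)_{z\in\Q}\eqd\big(\cA_{t-s}(z)\big)_{z\in\Q}$.
\item[(A$_-$)] $\big(\cM_{s,t}(y+z,y)\big)_{z\in\Q}\eqd\big(\cA_{t-s}(z)\big)_{z\in\Q}$.
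\end{itemize}
The directed landscape is continuous and satisfies all five \cite{DOV}.

\begin{theorem}\label{main}
In each of the following cases, $\cM$ extends to a continuous function on $\{(x,s;y,t)\in\R^4:s<t\}$, which is a directed landscape.

\medskip\noindent\fbox{\bf Case 1:} $\cM$ satisfies {\rm(I)}, {\rm(T)}, {\rm(A$_+$)} and {\rm(A$_-$)}.

\medskip\noindent\fbox{\bf Case 2:} $\cM$ satisfies {\rm(I)}, {\rm(C)} and one of {\rm(A$_+$)}, {\rm(A$_-$)}.
\end{theorem}

\begin{corollary}\label{corlpp}
If \eqref{lpp} holds, then the field \eqref{field} converges to $\cL$ in finite-dimensional distributions.
\end{corollary}

\begin{corollary}\label{corsheet}
If $S$ solves \eqref{fixed} and $S(y+\cdot,y)\eqd\cA_1$ for each $y$, then $S$ is an Airy sheet.
\end{corollary}

The closest earlier result is the following one, which we use in the last step of the proof.

\begin{theorem}[Dauvergne and Zhang {\cite[Theorem 1.1]{DZ}}]\label{DZ}
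Suppose that $\cM$ satisfies {\rm(I)} and {\rm(T)}, and that for each $(x,s)\in\Q^2$ the space-time process $(y,t)\mapsto\cM(x,s;y,t)$ has the same law as $(y,t)\mapsto\cL(x,s;y,t)$. Then $\cM$ has a continuous extension, which is a directed landscape.
\end{theorem}

This hypothesis prescribes all multi-time laws from a point. A second version in \cite{DZ} prescribes instead the multipoint laws of the KPZ fixed point \cite{MQR} from a dense set of initial data. To our knowledge it has been open whether the single-time, single-source law \eqref{airy} suffices. The gap can be described as follows. For $h:\Q\to[-\infty,\infty)$ put
\[
h\diamond\cM_{s,t}(y):=\sup_{x\in\Q}\big(h(x)+\cM_{s,t}(x,y)\big).
\]
Condition (A$_-$) says exactly that, for every $h$, the processes $h\diamond\cM_{s,t}$ and $h\diamond\cL_{s,t}$ have the same \emph{one-point} laws. We must recover their joint laws, without even knowing that distant regions of space evolve independently.

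Our main tool is the Brownian scattering transform of Quastel and Remenik \cite{QR1} and Matetski, Quastel and Remenik \cite{MQR}. It expresses these laws as Fredholm determinants, which in the one-point case are tau functions of the KP equation \cite{QR2}. In Section 2 we write their kernels as double contour integrals of a function $K_h(u,v)$. In Section 3 we prove that, up to explicit exponential factors, $K_h$ and its $2\times2$ minors are martingales when $h$ evolves by $\cM$. The upper tail of the one-point determinant gives this only for confluent minors; to separate the spectral variables we add a source far away. In Section 4 these two identities cancel the first two terms in the Taylor expansion of any multipoint determinant, and the theorem follows by replacing $\cM$ with $\cL$ one time slice after another. This form of Lindeberg's method is taken from \cite{DZ}. The identity for minors plays the role of the rank one property used in \cite{NQR2,MQR2} to verify Kolmogorov's equation for TASEP and polynuclear growth. Two regularity estimates are proved in the appendix.

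The following questions remain open.
\begin{enumerate}
\item Can the Airy marginals be replaced by the Tracy--Widom law of each single variable $\cM(x,s;y,t)$?
\item Is one of the conditions (A$_\pm$) enough in Case 1?
\item Theorem \ref{DZ} also holds on a bounded time interval, while our proof uses arbitrarily large times. Does Theorem \ref{main} hold on a bounded interval?
\end{enumerate}

\section{Brownian scattering revisited}

In this section we put the formula of \cite{MQR} in the form we need and collect the estimates that go with it. For $(u,v)\in\C^2$ we always write
\[
\sigma:=u+v,\qquad\theta:=\tfrac13(u^3+v^3),\qquad\rho:=1+|u|+|v|.
\]
The symbol $\|\cdot\|_p$ denotes the $L^p(\PP)$ norm, $1\le p<\infty$. By \emph{Vitali's theorem} we mean that a locally bounded sequence of holomorphic functions on a domain of $\C^d$ converges locally uniformly as soon as it converges on a nonempty open subset of $\R^d$ contained in the domain.

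\subsection{The scattering function}

A \emph{profile} is a function $h:\Q\to[-\infty,\infty)$ that is bounded above and not identically $-\infty$. Its support is the set where $h>-\infty$, and $h$ is called \emph{finite} if its support is finite. The narrow wedge $\delta_x$ equals $0$ at $x$ and $-\infty$ elsewhere. The truncation $h^{[m]}$ equals $h$ on $[-m,m]$ and $-\infty$ elsewhere.

Let $B$ be a two-sided Brownian motion with $B(0)=0$ and $\operatorname{Var}B(y)=2|y|$, independent of everything else. Let $\EB$ be the expectation over $B$ alone, and put $X_h:=\sup_{\Q}(h-B)$. If $h$ is supported in $[m_-,m_+]$, define
\begin{equation}\label{defk}
k_h(u,v):=e^{m_-u^2-m_+v^2}\,\EB\, e^{u(X_h+B(m_-))+v(X_h+B(m_+))},
\qquad K_h(u,v):=\frac{k_h(u,v)}{u+v}.
\end{equation}
The variables $X_h+B(m_\pm)$ have Gaussian tails and depend only on the increments of $B$ in $[m_-,m_+]$. Hence $k_h$ is entire and independent of the choice of $m_\pm$, and
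\begin{equation}\label{cov}
k_{\delta_0}=1,\qquad k_{h(\cdot-y)+c}=e^{\sigma c+(u^2-v^2)y}k_h,\qquad k_{h(-\cdot)}(u,v)=k_h(v,u).
\end{equation}
For real $u,v$ with $\sigma>0$, the Cameron--Martin formula gives
\begin{equation}\label{real}
k_h(u,v)=\EB\, e^{\sigma\sup(h-B^{u,v})},\qquad B^{u,v}(y):=B(y)+2uy_-+2vy_+ ,
\end{equation}
where $y_\pm:=\max(\pm y,0)$. If $h\equiv-\infty$ and $\Re\sigma>0$, we set $k_h:=0$.

\begin{lemma}\label{step}
Let $h'\le h$ be supported in $[-m,m]$, and let $h\le A-D$ wherever $h\neq h'$, with $A,D\ge0$. Then
\[
|k_h-k_{h'}|\le16\exp\big(3\rho A+5\rho^2m-\lambda D\big),
\]
where one may take $\lambda=\Re\sigma$ if $\Re\sigma>0$, and $\lambda=\rho$ if $h'(0)\ge-A$.
\end{lemma}

\begin{lemma}\label{growth}
Let $h(y)\le A-ay^2$, with $A\ge0$ and $a>0$. Then $k_h:=\lim_mk_{h^{[m]}}$ exists locally uniformly on $\{\Re\sigma>0\}$, and on $\C^2$ if $h(0)\ge-A$. If $\Re\sigma\ge\rho/3$ or $h(0)\ge-A$, then
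\begin{equation}\label{cubic}
|k_h(u,v)|\le C_a\exp\big(3\rho A+5\rho^2+40\rho^3/a\big).
\end{equation}
If $h_n\uparrow h$, then $k_{h_n}\to k_h$ on $\{\Re\sigma>0\}$. Formulas \eqref{cov} and \eqref{real} remain valid.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{step}]
Let $B^*:=\sup_{[-m,m]}|B|$. The reflection principle gives $\EB e^{bB^*}\le8e^{b^2m}$ for $b\ge0$. Take $m_\pm=\pm m$ in \eqref{defk}. Then
\[
|k_h-k_{h'}|\le e^{\rho^2m}\,\EB\big[\,|e^{\sigma X_h}-e^{\sigma X_{h'}}|\,e^{\rho B^*}\big].
\]
If $X_h\ne X_{h'}$, then both $X=X_h$ and $X=X_{h'}$ satisfy $X\le A-D+B^*$. If $h'(0)\ge-A$, they also satisfy $X\ge-A$, so that $|X|\le X+2A$. In either case of the lemma we get $|e^{\sigma X}|\le e^{3\rho A+\rho B^*-\lambda D}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{growth}]
We have $|k_{h^{[0]}}|\le e^{\rho A}$, and Lemma \ref{step} gives
\begin{equation}\label{shell}
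|k_{h^{[m+1]}}-k_{h^{[m]}}|\le16\exp\big(3\rho A+5\rho^2(m+1)-\lambda am^2\big),\qquad m\ge0.
\end{equation}
This is summable, locally uniformly. When $\lambda\ge\rho/3$ we have $5\rho^2m-\lambda am^2/2\le40\rho^3/a$, whence \eqref{cubic}. Formula \eqref{real} extends by monotone convergence. It gives $k_{h_n}\to k_h$ at real points, and Vitali's theorem gives the rest. Applying this to the translates of $h^{[m]}$ extends \eqref{cov}.
\end{proof}

\subsection{Double integral kernels}

Let $\Gamma_0$ be the union of the rays $e^{\pm\ii\pi/3}\R_+$, oriented upwards, and let $\Gamma:=1+\Gamma_0$. On $\Gamma\times\Gamma$,
\begin{equation}\label{contour}
\Re u,\Re v\ge1,\qquad\Re\sigma\ge\rho/3,\qquad\Re\theta\le-\rho^3/12+C\rho^2 .
\end{equation}
Fix $T>0$, points $y_1<\dots<y_n$ and levels $r_1,\dots,r_n$. To a function $K$ on $\Gamma\times\Gamma$ we attach the following kernel on $\{1,\dots,n\}\times\R_+$:
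\begin{equation}\label{kernel}
\begin{aligned}
\cK_T[K](i,z;j,z'):={}&-\mathbf 1_{i<j}\,\frac{e^{-(z+r_i-z'-r_j)^2/(4(y_j-y_i))}}{\sqrt{4\pi(y_j-y_i)}}\\
&+\frac1{(2\pi\ii)^2}\int_\Gamma\!du\int_\Gamma\!dv\;e^{T\theta-y_iu^2+y_jv^2-(z+r_i)u-(z'+r_j)v}K(u,v).
\end{aligned}
\end{equation}
Let $\cD_T(K)$ be the Fredholm series $\det(I-\cK_T[K])$. Put
\[
d\nu(u):=|e^{Tu^3/3}|\,e^{|u|^2\max_i(|y_i|+|r_i|)}|du|,\qquad
\|K\|:=\iint_{\Gamma\times\Gamma}|K|\,d\nu\,d\nu .
\]
Multiplying \eqref{kernel} by $e^{(iz-jz')/(2n)}$ does not change the series, and the resulting kernel is bounded by
\begin{equation}\label{had}
C(1+\|K\|)\,e^{-(z+z')/(4n)}.
\end{equation}
By Hadamard's inequality, the series converges uniformly on bounded sets of $L^1(\nu\otimes\nu)$. In particular $\cD_T$ is continuous.

\begin{proposition}\label{det}
If $h$ is finite, or if $h(y)\le A-ay^2$ with $aT\ge500$, then
\begin{equation}\label{detformula}
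\PP\big(h\diamond\cL_{0,T}(y_i)\le r_i,\ 1\le i\le n\big)=\cD_T(K_h).
\end{equation}
\end{proposition}

\begin{proof}
Let $h$ be finite and supported in $(-m,m)$. Then $h\diamond\cL_{0,T}$ is the KPZ fixed point started from $h$ \cite{NQR1}. We use its transition probabilities from \cite{MQR}, in the form given in \cite[Section 1.1]{QR2}. The left side of \eqref{detformula} is the Fredholm determinant of \eqref{kernel}, with the double integral replaced by
\[
\iint_{\R^2}\Psi_{-m-y_i}(b-z-r_i)\,P^{\rm Hit}(b,b')\,\Psi_{y_j-m}(b'-z'-r_j)\,db\,db'.
\]
Here $\Psi_x(b):=\frac1{2\pi\ii}\int_\Gamma e^{Tu^3/3+xu^2+bu}du$, and $P^{\rm Hit}(b,b')$ is the transition density from $(-m,b)$ to $(m,b')$ of a Brownian motion of diffusivity $2$, restricted to the paths that meet the hypograph of $h$. When $b$ is distributed by Lebesgue measure, the path is $\xi+B$ with $\xi$ distributed by Lebesgue measure. It meets the hypograph exactly when $\xi\le X_h$. Therefore
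\[
e^{-m(u^2+v^2)}\iint e^{ub+vb'}P^{\rm Hit}(b,b')\,db\,db'=K_h(u,v),\qquad u,v\in\Gamma .
\]
The integral of the absolute value is at most $e^{C\rho^2}$, so Fubini's theorem gives \eqref{kernel}.

In general, take finite profiles $h_l\uparrow h$. The probabilities converge, and $\|K_{h_l}-K_h\|\to0$ by Lemma \ref{growth}, \eqref{contour} and dominated convergence, since $40/a<T/12$.
\end{proof}

\subsection{Random profiles}

\emph{From now until the proof of Theorem \ref{main}, and in the appendix, $\cM$ satisfies {\rm(I)}, {\rm(C)} and {\rm(A$_-$)}.} These hypotheses are preserved by rational translations and, since $\cA$ is reversible, by the reflection of space. The next lemma is proved in the appendix.

\begin{lemma}\label{shape}
There is an absolute constant $C$ with the following property. For rational $s<t$ and $\varepsilon:=t-s$, there is a function $\Xi_{s,t}\ge0$ of $\cM_{s,t}$ such that $\E e^{\lambda\Xi_{s,t}}\le Ce^{C\lambda^3}$ for $\lambda\ge0$, and
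\[
\cM_{s,t}(x,y)\le\varepsilon^{1/3}\Big(\Xi_{s,t}+2\log\big(2+\varepsilon^{-2/3}|x|\big)\Big)-\frac{(x-y)^2}{4\varepsilon}
\qquad\text{for all }x,y\in\Q .
\]
\end{lemma}

In particular, if $h_0$ is finite and $0<r\le t$, then
\begin{equation}\label{parab}
h_0\diamond\cM_{s,s+r}(y)\le C(h_0,t)+t^{1/3}\,\Xi_{s,s+r}-\frac{y^2}{8t}.
\end{equation}

Call a random profile $h$ \emph{tame} if there are constants $a,C>0$ and a random variable $A\ge0$ such that
\[
h(y)\le A-ay^2,\qquad h(0)\ge-A,\qquad \E e^{\lambda A}\le Ce^{C\lambda^3}\quad(\lambda\ge0).
\]
A family is \emph{uniformly tame} if the same $a$ and $C$ work for all its members. By \eqref{parab} and the lower tail of the Tracy--Widom law \cite{TW}, the profile $h_0\diamond\cM_{s,t}$ is tame whenever $h_0$ is finite. For a tame profile, $k_h$ is entire, and \eqref{cubic} and \eqref{shell} give
\begin{equation}\label{Lp}
\|k_h(u,v)\|_p\le e^{C_p\rho^3}\ \text{ on }\C^2,\qquad
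\|k_h-k_{h^{[m]}}\|_p=O(e^{-am^2/2})\ \text{ locally uniformly}.
\end{equation}
The constants are uniform over uniformly tame families.

\section{Upper tails, distant wedges and a bilinear identity}

In this section the rational times $s<t$ are fixed and $\varepsilon:=t-s$. An \emph{evolved profile} is a random profile $h=h_0\diamond\cM_{s,t}$ with $h_0$ deterministic and finite. For such a profile we put
\[
\bar K:=e^{\varepsilon\theta}K_{h_0},\qquad \tilde K_h:=K_h-\E K_h .
\]

\begin{theorem}\label{bilinear}
For every evolved profile and all positive $u,v,u_i,v_j$,
\begin{equation}\label{ids}
\E K_h(u,v)=\bar K(u,v),\qquad
\E\det\big[K_h(u_i,v_j)\big]_{i,j=1}^2=\det\big[\bar K(u_i,v_j)\big]_{i,j=1}^2 .
\end{equation}
\end{theorem}

Given the first identity, the second one amounts to the vanishing of
\[
\Omega_h(u_1,u_2;v_1,v_2):=\frac{\E\det[\tilde K_h(u_i,v_j)]_{i,j=1}^2}{(u_1-u_2)(v_1-v_2)} .
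\]
By antisymmetry of the numerator, $\Omega_h$ is holomorphic when all four variables have positive real part. The theorem will follow from two propositions.

\begin{proposition}\label{confluent}
Every evolved profile satisfies $\E k_h=e^{\varepsilon\theta}k_{h_0}$ on $\C^2$, and $\Omega_h(u,u;v,v)=0$ for $u,v>0$.
\end{proposition}

\begin{proposition}\label{separate}
Fix $v_1,v_2>0$, possibly equal. Suppose that $\Omega_h(u,u;v_1,v_2)=0$ for all $u>0$ and all evolved profiles. Then $\Omega_h(u_1,u_2;v_1,v_2)=0$ for all $u_1,u_2>0$ and all evolved profiles.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{confluent}]
\emph{Step 1: an exact identity.} Let $T>0$ and $y$ be rational, with $T$ large. By (C), we have $h_0\diamond\cM_{s,t+T}=h\diamond\cM_{t,t+T}$, and by (I), $h$ is independent of $\cM_{t,t+T}$. Compute the probability that either side is at most $r$ at the point $y$, using (A$_-$) and Proposition \ref{det} with $n=1$. This gives
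\begin{equation}\label{onepoint}
\cD_T(\bar K)=\cD_{T+\varepsilon}(K_{h_0})=\E\,\cD_T(K_h),
\end{equation}
and each determinant here lies in $[0,1]$.

\emph{Step 2: the upper tail.} Fix rational $\alpha,\beta>0$, and take $y=T(\alpha-\beta)/2$ and $r=T\alpha\beta$. With $u=\alpha+w$ and $v=\beta+w'$, one has
\[
T\theta-y(u^2-v^2)-r\sigma=-\frac{T(\alpha+\beta)^3}6+T\phi(w)+T\phi(w'),
\qquad\phi(w):=\frac{\alpha+\beta}2w^2+\frac{w^3}3 .
\]
By \eqref{cubic} we may shift the contours so that $w,w'\in\Gamma_0$. On $\Gamma_0$,
\begin{equation}\label{descent}
\Re\phi(w)=-\tfrac14(\alpha+\beta)|w|^2-\tfrac13|w|^3 .
\end{equation}
Put $\eta:=e^{-T(\alpha+\beta)^3/6}$ and $d\mu(w):=e^{T\phi(w)}dw/(2\pi\ii)$. For $K=K_h$ or $K=\bar K$, the kernel $\cK=\cK_T[K]$ is
\[
\cK(z,z')=\eta\iint K(u,v)\,e^{-uz-vz'}\,d\mu(w)\,d\mu(w').
\]
This is an integral of rank one operators on $L^2(\R_+)$, and the kernels $e^{-uz-vz'}$ have trace norm at most $(4\alpha\beta)^{-1/2}$. Let $\tau$ be the trace norm of $\cK$. By \eqref{Lp}, \eqref{descent} and Minkowski's inequality, $\E\tau^3=O(\eta^3)$ as $T\to\infty$.

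Write $e_j[K]:=\tr\Lambda^j\cK$, so that $|e_j|\le\tau^j/j!$. Then
\[
\big|\cD_T(K)-1+e_1[K]-e_2[K]\big|\le3\tau^3 .
\]
For $\tau\le1$ this follows from the Fredholm series, and for $\tau>1$ from $0\le\cD_T(K)\le1$. Thus \eqref{onepoint} becomes
\begin{equation}\label{twoterms}
\E e_1[K_h]-e_1[\bar K]=\E e_2[K_h]-e_2[\bar K]+O(\eta^3).
\end{equation}
Computing $\tr\cK$ and $\tr\cK^2$, we find
\[
e_1[K]=\eta\int\frac{K(u,v)}{u+v}\,d\mu^{\otimes2},\qquad
e_2[K]=\frac{\eta^2}4\int\det[K(u_i,v_j)]\,\det\Big[\frac1{u_i+v_j}\Big]\,d\mu^{\otimes4}.
\]

\emph{Step 3: the two leading orders.} Substitute $w=\zeta/\sqrt T$. The measure $\sqrt T\,d\mu$ tends to $d\mu_\infty:=e^{(\alpha+\beta)\zeta^2/2}d\zeta/(2\pi\ii)$, which satisfies
\[
\int d\mu_\infty=\frac1{\sqrt{2\pi(\alpha+\beta)}},\qquad
\iint(\zeta_1-\zeta_2)^2\,d\mu_\infty\,d\mu_\infty=-\frac1{\pi(\alpha+\beta)^2}.
\]
By \eqref{descent}, dominated convergence applies to integrands bounded by $Ce^{C|w|^3}$. So the left side of \eqref{twoterms} equals
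\[
\frac\eta T\left(\frac{\E K_h(\alpha,\beta)-\bar K(\alpha,\beta)}{2\pi(\alpha+\beta)^2}+o(1)\right),
\]
while the right side is $O(\eta^2)$. Hence $\E K_h=\bar K$ at positive rational points, and the first assertion follows by analyticity.

The left side of \eqref{twoterms} is therefore exactly zero. By Cauchy's determinant formula,
\begin{align*}
O(\eta^3)&=\frac{\eta^2}4\int\Omega_h(u_1,u_2;v_1,v_2)\,
\frac{(u_1-u_2)^2(v_1-v_2)^2}{\prod_{i,j}(u_i+v_j)}\,d\mu^{\otimes4}\\
&=\frac{\eta^2}{T^4}\left(\frac{\Omega_h(\alpha,\alpha;\beta,\beta)}{4\pi^2(\alpha+\beta)^8}+o(1)\right).
\end{align*}
The growth bound on $\Omega_h$ needed here follows from \eqref{Lp} and Cauchy's estimates. Since $\eta T^4\to0$, we get $\Omega_h(\alpha,\alpha;\beta,\beta)=0$. Continuity completes the proof.
\end{proof}

The proof of Proposition \ref{separate} rests on two lemmas about a narrow wedge placed far to the left. Let $\ell\to\infty$ through multiples of $4$. For a fixed $\kappa<0$, put
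\[
g_\ell(y):=\cM_{s,t}(-\ell,y-\ell),\qquad f_\ell(y):=g_\ell(y+\ell)+2\kappa\ell,\qquad Z_\ell:=e^{-\varepsilon\theta}k_{g_\ell}.
\]
Lemma \ref{shape}, applied to translates of $\cM$, shows that the $g_\ell$ are uniformly tame. Proposition \ref{confluent} and \eqref{cov} give $\E Z_\ell=1$. If $h$ is the evolved profile of $h_0$, then $h\vee f_\ell$ is the evolved profile of $h_0\vee(\delta_{-\ell}+2\kappa\ell)$.

\begin{lemma}\label{far}
Let $h$ be an evolved profile and $\gamma_\ell(u):=(4\pi\ell)^{-1/2}e^{-\ell(u-\kappa)^2}$. On the domain $\Re u>0$, $0<\Re v<-\kappa$,
\begin{equation}\label{fareq}
K_{h\vee f_\ell}(u,v)-K_h(u,v)=\gamma_\ell(u)\left(\frac{k_{g_\ell}(u,-\kappa)\,k_h(\kappa,v)}{(\kappa-u)(\kappa+v)}+o(1)\right).
\end{equation}
The error term and its derivatives in $u,v$ tend to zero in every $L^p$, locally uniformly. The same formula holds with $h$ replaced by a finite profile and $g_\ell$ replaced by $\delta_0$.
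\end{lemma}

\begin{lemma}\label{weak}
For every $(u,v)\in\C^2$, $Z_\ell(u,v)\to1$ weakly in $L^2(\PP)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{far}]
Let $(u,v)$ range over a compact subset of the domain.

\emph{Step 1: separating the supports.} Put $h':=h^{[\ell/4]}$, $g':=g_\ell^{[\ell/4]}$ and $f':=g'(\cdot+\ell)+2\kappa\ell$. Put also $H:=h\vee f_\ell$ and $H':=h'\vee f'$. Choose $a$ and $A=A_\ell$ that witness the uniform tameness of both $h$ and $g_\ell$. If $H(y)\ne H'(y)$, then either $|y|>\ell/4$ and $H(y)\le A-ay^2$, or $|y+\ell|>\ell/4$ and $H(y)\le A-a(y+\ell)^2$. In both cases
\[
H(y)\le A-\tfrac a{41}(y^2+\ell^2).
\]
Moreover $H'(0)\ge-A$, and $H'$ is supported in $[-2\ell,2\ell]$. Apply Lemma \ref{step} to each step of the chain $H'\le H^{[2\ell]}\le H^{[2\ell+1]}\le\cdots$ and sum. This gives $\|k_H-k_{H'}\|_p=O(e^{-c\ell^2})$ for some $c>0$. By \eqref{Lp}, the same bound holds for $k_h-k_{h'}$ and $k_{g_\ell}-k_{g'}$, locally uniformly on $\C^2$. These errors are negligible compared with $\gamma_\ell$, so it suffices to prove \eqref{fareq} for $h',g',f'$. For the last assertion of the lemma this step is not needed.

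\emph{Step 2: a product formula.} For real $X$ and $Y$,
\begin{equation}\label{mellin}
\frac{e^{\sigma\max(X,Y)}-e^{\sigma Y}}\sigma=\frac1{2\pi\ii}\int_{\kappa+\ii\R}\frac{e^{(u-w)X+(w+v)Y}}{(w-u)(w+v)}\,dw .
\end{equation}
Indeed, both poles lie to the right of the contour, which can be closed to the left if $X\le Y$ and to the right if $X>Y$. Take $X=X_{f'}$ and $Y=X_{h'}$. For large $\ell$, the profile $f'$ is supported in $[m_-,m_0]$ and $h'$ in $[m_0,m_+]$, where $m_\pm:=\pm2\ell$ and $m_0:=-\ell/2$. The exponent $(u-w)X+(w+v)Y+uB(m_-)+vB(m_+)$ is the sum of
\[
u\big(X+B(m_-)\big)-w\big(X+B(m_0)\big)\qquad\text{and}\qquad w\big(Y+B(m_0)\big)+v\big(Y+B(m_+)\big).
\]
These two terms depend on the increments of $B$ in disjoint intervals. As \eqref{mellin} converges absolutely, \eqref{defk} and Fubini's theorem yield
\begin{equation}\label{product}
K_{h'\vee f'}(u,v)-K_{h'}(u,v)=\frac1{2\pi\ii}\int_{\kappa+\ii\R}\frac{k_{f'}(u,-w)\,k_{h'}(w,v)}{(w-u)(w+v)}\,dw .
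\end{equation}

\emph{Step 3: the saddle point.} Write $w=\kappa+\ii\xi$. By \eqref{cov}, the right side of \eqref{product} equals
\[
\frac{e^{-\ell(u-\kappa)^2}}{2\pi}\int_\R e^{-\ell\xi^2}J_\ell(\xi)\,d\xi,\qquad
J_\ell(\xi):=\frac{k_{g'}(u,-w)\,k_{h'}(w,v)}{(w-u)(w+v)} .
\]
Taking absolute values in \eqref{defk}, with the interval $[-\ell/4,\ell/4]$, gives
\[
|k_{h'}(w,v)|\le e^{\ell(\xi^2+(\Im v)^2)/4}\,k_{h'}(\kappa,\Re v),
\]
and similarly for $g'$. Hence $\|J_\ell(\xi)\|_p\le Ce^{\ell\xi^2/2+C\ell}$. For a sufficiently large constant $\xi_0$, the range $|\xi|>\xi_0$ therefore contributes $O(e^{-\ell})$ to the integral, in $L^p$. On $|\xi|\le\xi_0$, both $J_\ell$ and $\partial_\xi J_\ell$ are bounded in $L^p$ uniformly in $\ell$, by \eqref{Lp} and Cauchy's estimates. So the integral equals $\sqrt{\pi/\ell}\,\big(J_\ell(0)+O(\ell^{-1/2})\big)$ in $L^p$, which proves \eqref{fareq}. The error term is holomorphic in $(u,v)$, so Cauchy's estimates control its derivatives.
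\end{proof}

\begin{proof}[Proof of Lemma \ref{weak}]
Let $u>0$ and $0<v<-\kappa$, and take expectations in \eqref{fareq}. By Proposition \ref{confluent} and the last assertion of Lemma \ref{far}, the left side has expectation
\[
e^{\varepsilon\theta}\big(K_{h_0\vee(\delta_{-\ell}+2\kappa\ell)}-K_{h_0}\big)(u,v)
=\gamma_\ell(u)\left(\frac{e^{\varepsilon(u^3+v^3)/3}\,k_{h_0}(\kappa,v)}{(\kappa-u)(\kappa+v)}+o(1)\right).
\]
Consequently $\E[Z_\ell(u,-\kappa)k_h(\kappa,v)]\to e^{\varepsilon(\kappa^3+v^3)/3}k_{h_0}(\kappa,v)=\E k_h(\kappa,v)$. By \eqref{Lp} and Vitali's theorem,
\begin{equation}\label{decor}
\E\big[\big(Z_\ell(u,-w)-1\big)\,k_h(w,v)\big]\longrightarrow0\qquad\text{for all }(u,w,v)\in\C^3 .
\end{equation}
Now take $h_0=\delta_{-\ell'}$. By \eqref{cov}, $k_h$ is then $Z_{\ell'}$ times a nonzero deterministic factor. Take also $w=\bar u$ and $v=-u$, so that $Z_{\ell'}(w,v)$ is the complex conjugate of $Z_{\ell'}(u,-\bar u)$. The variables $Y_\ell:=Z_\ell(u,-\bar u)-1$ are centered and bounded in $L^2$, and \eqref{decor} says that $\E\,Y_\ell\overline{Y_{\ell'}}\to0$ for each fixed $\ell'$. A bounded sequence in a Hilbert space with this property tends weakly to zero.

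For $V\in L^2$, the entire functions $\E[(Z_\ell(u,v)-1)V]$ are locally bounded. We have just shown that they tend to zero at $(u,v)=(x+\ii y,-x+\ii y)$ for all $(x,y)\in\R^2$. Vitali's theorem, in the coordinates $(x,y)\in\C^2$, shows that they tend to zero everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{separate}]
For functions $F,G$ of $v$, put
\[
F\wedge G:=\frac{F(v_1)G(v_2)-F(v_2)G(v_1)}{v_2-v_1},
\]
to be read as $(FG'-F'G)(v_1)$ if $v_1=v_2$. Then
\begin{align*}
\E\big[\tilde K_h(u_1,\cdot)\wedge\tilde K_h(u_2,\cdot)\big]&=(u_2-u_1)\,\Omega_h(u_1,u_2;v_1,v_2),\\
\E\big[\tilde K_h(u,\cdot)\wedge\partial_u\tilde K_h(u,\cdot)\big]&=\Omega_h(u,u;v_1,v_2).
\end{align*}
Fix $u>0$ and $\kappa<-\max(v_1,v_2)$. Let $G_\ell$ be the expression in large parentheses in \eqref{fareq}, minus its mean. Then $\tilde K_{h\vee f_\ell}=\tilde K_h+\gamma_\ell G_\ell$, and $G_\ell$ and its derivatives are bounded in $L^2$. Apply the hypothesis to both $h\vee f_\ell$ and $h$. Since $G_\ell\wedge G_\ell=0$ and $\gamma_\ell(u)\to0$, we obtain
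\[
0=\Omega_{h\vee f_\ell}(u,u;v_1,v_2)-\Omega_h(u,u;v_1,v_2)
=\gamma_\ell'(u)\,\E\big[\tilde K_h(u,\cdot)\wedge G_\ell(u,\cdot)\big]+O(\gamma_\ell(u)).
\]
But $\gamma_\ell'=-2\ell(u-\kappa)\gamma_\ell$, so the last expectation tends to zero. Since $\tilde K_h$ is centered, the centering of $G_\ell$ plays no role in it. Dropping a nonzero constant factor, we get
\[
\E\Big[Z_\ell(u,-\kappa)\;\tilde K_h(u,\cdot)\wedge K_h(\kappa,\cdot)\Big]\longrightarrow0 .
\]
The variable multiplying $Z_\ell$ lies in $L^2$ and does not depend on $\ell$. Lemma \ref{weak} therefore gives
\[
\E\big[\tilde K_h(u,\cdot)\wedge\tilde K_h(\kappa,\cdot)\big]=\E\big[\tilde K_h(u,\cdot)\wedge K_h(\kappa,\cdot)\big]=0 .
\]
The left side is meromorphic in $\kappa\in\C$, with poles at most at $-v_1$ and $-v_2$. It vanishes on a half-line, hence also for $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
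The first identity is contained in Proposition \ref{confluent}. That proposition and Proposition \ref{separate}, with $v_1=v_2$, give $\Omega_h(u_1,u_2;v,v)=0$. This holds equally for the spatial reflection of $\cM$, and reflection interchanges $u$ and $v$ by \eqref{cov}. Hence $\Omega_h(u,u;v_1,v_2)=0$. A second application of Proposition \ref{separate} gives $\Omega_h=0$.
\end{proof}

\section{Martingales for multipoint determinants}

The identities \eqref{ids} were obtained from the determinant with $n=1$. We now apply them to the determinants with arbitrary $n$. Let $\cL$ be independent of $\cM$. Equalities in law below are between processes on $\Q$.

\begin{theorem}\label{exchange}
There is an absolute rational constant $c_*\in(0,1)$ such that
\[
h_0\diamond\cM_{s,t}\diamond\cL_{t,T}\eqd h_0\diamond\cL_{s,T}
\]
for every profile $h_0$ and all rational $s<t<T$ with $t-s\le c_*(T-s)$.
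\end{theorem}

By translation and monotone approximation, we may assume that $s=0$ and that $h_0$ is finite. For rational $r>0$ put $h_r:=h_0\diamond\cM_{0,r}$. For an integer $m\ge1$ put
\[
N_r:=e^{-r\theta}K_{h_r},\qquad t_j:=jt/m,\qquad\Delta_j:=N_{t_{j+1}}-N_{t_j}\quad(0\le j<m),
\]
and let $\cF_j$ be generated by $\cM_{t_0,t_1},\dots,\cM_{t_{j-1},t_j}$. The proof uses two lemmas.

\begin{lemma}\label{mart}
When all spectral variables have positive real part,
\begin{equation}\label{marteq}
\E\big[\Delta_j(u,v)\mid\cF_j\big]=0,\qquad
\E\big[\det[\Delta_j(u_a,v_b)]_{a,b=1}^2\mid\cF_j\big]=0 .
\end{equation}
Moreover $\sum_j\E|\Delta_j(u,v)|^3$ is at most $C\,\E|N_t(u,v)|^3$, with $C$ absolute, and tends to zero as $m\to\infty$.
\end{lemma}

\begin{lemma}\label{taylor}
Fix the data $T,y_i,r_i$ in \eqref{kernel}. Suppose that $\|K\|\le R$, $\|\Delta\|<\infty$, and that $\cD_T(K)$ and $\cD_T(K+\Delta)$ lie in $[0,1]$. Then
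\[
\Big|\cD_T(K+\Delta)-\cD_T(K)-\int P_K\,\Delta\,d\nu^{\otimes2}-\int Q_K\det[\Delta(u_a,v_b)]_{a,b=1}^2\,d\nu^{\otimes4}\Big|\le C_R\|\Delta\|^3 ,
\]
where the functions $P_K$ on $\Gamma^2$ and $Q_K$ on $\Gamma^4$ do not depend on $\Delta$, are continuous in $K$, and are bounded by $C_R$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mart}]
First let the variables be real and positive. With $K_{ab}:=K_h(u_a,v_b)$, the second identity in \eqref{ids} reads
\[
\E[K_{11}K_{22}]+\bar K_{12}\bar K_{21}=\E[K_{12}K_{21}]+\bar K_{11}\bar K_{22}.
\]
By \eqref{real} and monotone convergence, this identity and the first one in \eqref{ids} extend from finite initial profiles to arbitrary ones. By (I) and (C) we may apply them, conditionally on $\cF_j$, to the initial profile $h_{t_j}$. All terms are integrable by \eqref{Lp}. So $N_{t_j}$ and its $2\times2$ minors are martingales in $j$, which gives \eqref{marteq}. To pass to complex variables, multiply by a bounded $\cF_j$-measurable variable, take expectations and continue analytically.

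Burkholder's inequality gives
\[
\sum_j\E|\Delta_j|^3\le\E\Big(\sum_j|\Delta_j|^2\Big)^{3/2}\le C\,\E|N_t|^3 .
\]
For real $u,v>0$, Lemma \ref{holder} in the appendix gives $\|\Delta_j\|_6=O(m^{-1/5})$, uniformly in $j$. Since $\sum_j\E|\Delta_j|^2\le\E|N_t|^2$, H\"older's inequality yields
\[
\sum_j\E|\Delta_j|^3\le\Big(\sum_j\E|\Delta_j|^2\Big)^{3/4}\Big(\sum_j\E|\Delta_j|^6\Big)^{1/4}=O(m^{-1/20}).
\]
For a complex point $(u_0,v_0)$, choose for each $m$ variables $V_j$ with $\sum_j\E|V_j|^{3/2}\le1$ such that $\Phi_m:=\sum_j\E[V_j\Delta_j]$ takes the value $(\sum_j\E|\Delta_j|^3)^{1/3}$ at $(u_0,v_0)$. The functions $\Phi_m$ are holomorphic and locally bounded, and they tend to zero at real points. By Vitali's theorem, $\Phi_m(u_0,v_0)\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{taylor}]
For $p=(i,z)$ and $q=(j,z')$, the difference $\cK_T[K+\Delta]-\cK_T[K]$ has the form
\[
\iint\varphi_p(u)\,\psi_q(v)\,\Delta(u,v)\,d\nu\,d\nu,\qquad|\varphi_p|\le e^{-z},\quad|\psi_q|\le e^{-z'} .
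\]
Its $2\times2$ minor with rows $p_1,p_2$ and columns $q_1,q_2$ is therefore
\[
\int\varphi_{p_1}(u_1)\varphi_{p_2}(u_2)\,\psi_{q_1}(v_1)\psi_{q_2}(v_2)\,\det[\Delta(u_a,v_b)]\,d\nu^{\otimes4}.
\]
Expand the $k\times k$ determinant in the Fredholm series of $\cD_T(K+\Delta)$ in powers of $\Delta$. The linear part is a sum of at most $k^2$ entries of the difference, multiplied by cofactors of $\cK_T[K]$. The quadratic part is a sum of at most $k^4$ of the above minors, multiplied by complementary cofactors. By \eqref{had} and Hadamard's inequality we may integrate and sum over $k$. The linear and quadratic parts of $\cD_T(K+\Delta)$ thus have the stated form, with $|P_K|,|Q_K|\le C_R$.

The entire function $\zeta\mapsto\cD_T(K+\zeta\Delta/\|\Delta\|)$ is bounded by $C_R$ for $|\zeta|\le2$. So Cauchy's estimates prove the lemma when $\|\Delta\|\le1$. When $\|\Delta\|>1$, the left side is at most $1+C_R\|\Delta\|+2C_R\|\Delta\|^2$, which suffices.
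\end{proof}

\begin{proof}[Proof of Theorem \ref{exchange}]
Fix rational $y_1<\dots<y_n$ and real $r_1,\dots,r_n$. By \eqref{cubic}, \eqref{parab} and Lemma \ref{shape}, on $\Gamma\times\Gamma$ we have
\[
\E|N_t(u,v)|^3\le C\exp\big(C\rho^2+C_*t\rho^3\big),
\]
where $C$ depends on $h_0$ and $t$, but $C_*$ is absolute. Choose $c_*\le1/4001$ with $C_*c_*<1/12$. By \eqref{contour}, the function $\E|N_t|^3$ is integrable against the finite measure $\nu\otimes\nu$. Lemma \ref{mart}, Jensen's inequality and dominated convergence now give
\begin{equation}\label{third}
\E\|N_t\|<\infty,\qquad\sum_j\E\|\Delta_j\|^3\longrightarrow0\quad(m\to\infty).
\end{equation}
Since $(T-t)/(8t)\ge500$, Proposition \ref{det} and \eqref{parab} show that
\[
F_j:=\cD_T(N_{t_j})=\cD_{T-t_j}(K_{h_{t_j}})=\PP\big(h_{t_j}\diamond\cL_{t_j,T}(y_i)\le r_i\text{ for all }i\mid\cF_j\big)\in[0,1].
\]
We must prove that $\E F_m=F_0$.

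Let $J$ be the first $j$ with $\|N_{t_j}\|>R$, and let $J=m$ if there is none. The sequence $\|N_{t_j}\|$ is a submartingale, so Doob's inequality gives $\PP(J<m)\le\E\|N_t\|/R$. On the event $\{j<J\}\in\cF_j$, apply Lemma \ref{taylor} with $K=N_{t_j}$ and $\Delta=\Delta_j$. By \eqref{marteq} and Fubini's theorem, both integrals in that lemma have conditional mean zero. Summing over $j$, we obtain
\[
|\E F_m-F_0|\le|\E F_J-F_0|+\PP(J<m)\le C_R\sum_j\E\|\Delta_j\|^3+\frac{\E\|N_t\|}R .
\]
The left side depends on neither $m$ nor $R$. Let $m\to\infty$, using \eqref{third}, and then let $R\to\infty$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: reduction to the standing hypotheses.} In Case 1, conditions (I), (A$_+$) and (A$_-$) show that the supremum in (C) has the same law as the corresponding supremum for $\cL$. That is the law of $\cL_{r,t}(x,y)$, and hence of $\cM_{r,t}(x,y)$. By (T), the supremum is at most $\cM_{r,t}(x,y)$. The two are therefore equal almost surely, and we are in Case 2. The map sending $\cM(x,s;y,t)$ to $\cM(-y,-t;-x,-s)$ preserves (I) and (C), interchanges (A$_+$) and (A$_-$), and preserves the law of $\cL$ \cite{DOV}. So we may assume (I), (C) and (A$_-$).

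\emph{Step 2: fixed-time laws.} Let $h_0$ be finite, let $s<T$ be rational, and now write $h_r:=h_0\diamond\cM_{s,r}$. Put $s_j:=T-(1-c_*)^j(T-s)$ and $Y_j:=h_{s_j}\diamond\cL_{s_j,T}$ for $j\ge1$. Theorem \ref{exchange} gives $Y_1\eqd h_0\diamond\cL_{s,T}$. Applied conditionally on $h_{s_j}$, it also gives $Y_{j+1}\eqd Y_j$. For each $y\in\Q$,
\[
Y_j(y)-h_{s_j}(y)\ge\cL_{s_j,T}(y,y),\qquad h_T(y)-h_{s_j}(y)\ge\cM_{s_j,T}(y,y).
\]
Both right sides tend to zero in $L^1$. By (A$_-$), both left sides have mean
\[
\E\,h_0\diamond\cL_{s,T}(y)-\E\,h_0\diamond\cL_{s,s_j}(y),
\]
which tends to zero by the continuity of $\cL$ and uniform integrability. So both left sides tend to zero in $L^1$, and $Y_j(y)\to h_T(y)$ in $L^1$. Hence
\begin{equation}\label{fixedtime}
h_0\diamond\cM_{s,T}\eqd h_0\diamond\cL_{s,T}.
\end{equation}
By monotone approximation, \eqref{fixedtime} holds for every profile $h_0$.

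\emph{Step 3: multi-time laws.} For $s<t_1<\dots<t_k$, the profiles $\cM_{s,t_1}(x,\cdot),\dots,\cM_{s,t_k}(x,\cdot)$ form a Markov chain, by (I) and (C). By \eqref{fixedtime}, it has the same initial law and the same transitions as the corresponding chain for $\cL$. Thus Theorem \ref{DZ} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corlpp}]
By \eqref{lpp} and translation invariance, $\cM^n_{s,t}(x,x+\cdot)$ converges to $\cA_{t-s}$ in finite-dimensional distributions. The same holds for $\cM^n_{s,t}(y+\cdot,y)$. Indeed, rotating the lattice by $\pi$ changes $G$ only by the weights of the two endpoints, and these are negligible in probability.

Let $\cM$ be a subsequential limit in law of $\cM^n$ on $E^4_\uparrow$, where $E\supset\Q$ is a countable set of reals. Increments of $\cM^n$ over consecutive time intervals use disjoint sets of weights, and concatenation of paths gives the triangle inequality. Both properties pass to the limit. By Case 1, $\cM$ agrees on $\Q^4_\uparrow$ with a directed landscape $\cL$.

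For $(p;q)=(x,s;y,t)\in E^4_\uparrow$, take rational points $p'=(x',s')\to p$ and $q'=(y',t')\to q$, with $|x'-x|<s'-s$ and $|y'-y|<t-t'$. The variable
\[
\cM(p;q)-\cM(p;p')-\cL(p';q')-\cM(q';q)
\]
is nonnegative, and its mean tends to zero. Its second and fourth terms tend to zero in $L^1$. Hence $\cM(p;q)=\cL(p;q)$ almost surely, and the limit is identified.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsheet}]
For rational $t_0<\dots<t_k$, let the $\cM_{t_{i-1},t_i}$ be independent copies of $S_{t_i-t_{i-1}}$, restricted to $\Q^2$. Define the other increments between these times by (C). By \eqref{fixed} and continuity, these laws are consistent. Kolmogorov's extension theorem gives a function $\cM$ satisfying (I), (C) and (A$_-$), with $\cM_{0,1}\eqd S$ on $\Q^2$. Now apply Case 2.
\end{proof}

\appendix
\section{Two regularity estimates}

We use the following facts about $\cA$. It is stationary, $\cA(0)$ has the GUE Tracy--Widom law \cite{PS}, and $\sup_x(\cA(x)-x^2)$ has a rescaled GOE Tracy--Widom law \cite{J}. The upper tail of the latter is $O(e^{-cr^{3/2}})$, so that
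\begin{equation}\label{airysup}
\E\exp\Big(\lambda\sup_{[0,1]}\cA\Big)\le Ce^{C\lambda^3},\qquad\lambda\ge0 .
\end{equation}
The first proof bounds a supremum by prolonging the optimal path to a fixed point, a standard device in last passage percolation (see for instance \cite{BSS}).

\begin{proof}[Proof of Lemma \ref{shape}]
For $j\in\Z$ let $I_j:=\Q\cap[j\varepsilon^{2/3},(j+1)\varepsilon^{2/3})$, and fix $y_j\in I_j$. Let $(x^*,y^*)$ maximize $\cM_{s,t}$ over a finite subset of $I_i\times I_j$. By (C),
\[
\cM_{s,t}(x^*,y^*)+\cM_{t,t+\varepsilon}(y^*,y_j)\le\sup_{x\in I_i}\cM_{s,t+\varepsilon}(x,y_j).
\]
Multiply by $\lambda\varepsilon^{-1/3}$, with $\lambda\ge1$, exponentiate and take expectations. Given $\cM_{s,t}$, the second term on the left has mean at least $-C\varepsilon^{1/3}$, by (I) and (A$_-$). By Jensen's inequality, it contributes a factor at least $e^{-C\lambda}$. The right side is controlled by (A$_-$) and \eqref{airysup}. Put $S_{ij}:=\varepsilon^{-1/3}\sup_{I_i\times I_j}\cM_{s,t}$ and $d:=|i-j|$. Letting the finite set increase to $I_i\times I_j$, we obtain
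\[
\E e^{\lambda S_{ij}}\le C\exp\big(C\lambda^3-\tfrac\lambda2(d-1)_+^2\big).
\]
Define
\[
\Xi_{s,t}:=\sup_{i,j}\Big(S_{ij}+\tfrac14(d+1)^2-2\log(1+|i|)\Big)_+ .
\]
Bounding the supremum of the exponentials by their sum gives $\E e^{\lambda\Xi_{s,t}}\le Ce^{C\lambda^3}$ for $\lambda\ge1$, and hence for all $\lambda\ge0$. For $(x,y)\in I_i\times I_j$ we have $|x-y|\le(d+1)\varepsilon^{2/3}$ and $1+|i|\le2+\varepsilon^{-2/3}|x|$. This gives the bound on $\cM_{s,t}$.
\end{proof}

\begin{lemma}\label{holder}
Let $h_0$ be finite, let $h_r:=h_0\diamond\cM_{0,r}$, and fix $u,v,t>0$ and $p\ge1$. Then
\[
\|k_{h_{r+\varepsilon}}(u,v)-k_{h_r}(u,v)\|_p\le C\varepsilon^{1/5}\qquad\text{for all rational }0\le r<r+\varepsilon\le t .
\]
\end{lemma}

\begin{proof}
In this proof, moments are taken over both $\cM$ and $B$. Write $b:=B^{u,v}$ and $a:=1/(16t)$, and put
\[
X_r(\eta):=\sup_{x\in\Q}\big(h_r(x)-b(x)+\eta(1+x^2)\big),\qquad X_r:=X_r(0).
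\]
By \eqref{parab}, the variables $X_r(a)\ge X_r$ have exponential moments of every positive order, bounded uniformly in $r\le t$. For $x_0$ in the support of $h_0$ we have $X_r\ge h_0(x_0)+\cM_{0,r}(x_0,x_0)-b(x_0)$, with the middle term absent if $r=0$. So all absolute moments of $X_r$ and $X_r(a)$ are bounded as well. By \eqref{real} and the inequality $|e^{\sigma X}-e^{\sigma X'}|\le\sigma|X-X'|(e^{\sigma X}+e^{\sigma X'})$, it suffices to prove that $\|X_{r+\varepsilon}-X_r\|_p=O(\varepsilon^{1/5})$ for every $p$.

For the lower bound, let $x^*$ be the first rational, in a fixed enumeration, with $h_r(x^*)-b(x^*)\ge X_r-\varepsilon$. Then
\[
X_{r+\varepsilon}-X_r\ge\cM_{r,r+\varepsilon}(x^*,x^*)-\varepsilon\eqd\varepsilon^{1/3}\cA(0)-\varepsilon,
\]
because $x^*$ is independent of $\cM_{r,r+\varepsilon}$.

For the upper bound, the H\"older continuity and linear growth of $b$ provide a variable $\Lambda$, with all moments finite, such that
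\[
|b(x)-b(y)|\le\Lambda(1+|x|)\big(|x-y|^{1/3}+|x-y|\big)\qquad\text{for all }x,y .
\]
For $L\ge0$ one has $\sup_{d\ge0}\big(L(d^{1/3}+d)-d^2/(4\varepsilon)\big)\le C(L^{6/5}\varepsilon^{1/5}+L^2\varepsilon)$. Together with Lemma \ref{shape}, this gives
\[
\cM_{r,r+\varepsilon}(x,y)-b(y)\le-b(x)+\eta(1+x^2),\qquad\eta:=C\varepsilon^{1/5}\big(1+\Xi_{r,r+\varepsilon}+\Lambda^2\big).
\]
Hence $X_{r+\varepsilon}\le X_r(\eta)$, by (C). As $X_r(\cdot)$ is convex, on the event $\{\eta\le a\}$ we get $X_{r+\varepsilon}-X_r\le(\eta/a)(X_r(a)-X_r)$. On the complementary event, $\eta/a>1$. So in all cases
\[
X_{r+\varepsilon}-X_r\le\frac\eta a\big(X_r(a)-X_r+|X_{r+\varepsilon}|+|X_r|\big).
\]
The right side is $O(\varepsilon^{1/5})$ in every $L^p$, by the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
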